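# Balls maximize every radial nonlocal perimeter at fixed perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension and for every radial kernel, balls are the unique maximizers of the nonlocal perimeter among sets of given classical perimeter. For the fractional kernel this solves a problem of Maz'ya and proves a conjecture of Di Castro, Novaga, Ruffini and Valdinoci, previously known only in dimensions two and three. We deduce a sharp Sobolev inequality on $BV$. We also determine exactly when balls minimize a screened liquid drop energy at every volume. The proof combines a maximum principle in the range of the interaction with a sharp lower bound for $\int H^2$ in terms of area.

## 1. Introduction

Let $n\ge2$, let $P$ be De Giorgi's perimeter in $\mathbb R^n$, and let $\omega_k$ be the volume of the unit ball of $\mathbb R^k$. Sets are identified up to null sets. For a kernel $K\ge0$ with $\int\min(1,|z|)K(z)\,dz<\infty$, the nonlocal perimeter is
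$$
\operatorname{Per}_K(E)=\int_E\int_{\mathbb R^n\setminus E}K(x-y)\,dy\,dx=\int_{\mathbb R^n}|E\setminus(E+z)|\,K(z)\,dz .
$$
The kernel $|z|^{-n-s}$, $0<s<1$, gives the fractional perimeter $P_s$.

Cesaroni and Novaga [CN] bound $\operatorname{Per}_K(E)$ from below in terms of $|E|$. Their bound comes from the Riesz rearrangement inequality and is sharp for radially decreasing kernels. They also note that $\operatorname{Per}_K(E)$ is finite when the volume and classical perimeter are finite. This paper finds the sharp upper bound. Symmetrization does not give it, because it decreases both perimeters.

### Previous results

Maz'ya [Mz, Problem 1] asked for the best constant in
$$
P_s(E)\le C\,P(E)^{\frac{n-s}{n-1}}. \tag{1}
$$
Di Castro, Novaga, Ruffini and Valdinoci [DNRV] proved that extremal sets exist and conjectured that they are balls. This was proved for $n=2$ by Frank and Ivanisvili [FI] and, for $C^1$ domains, independently by Lin, Yang, Yang, Yuan and Zhang [LYYYZ]. Fan, Li and Zhang [FLZ] proved it for $n=3$ in December 2026, and record $n\ge4$ as open.

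### New results

Let $du$ be the uniform probability measure on $S^{n-1}$. For $r\ge0$ put
$$
D_r(E)=\int_{S^{n-1}}|E\setminus(E+ru)|\,du .
$$
If $P(E)<\infty$, define $R_E$ by $P(B_{R_E})=P(E)$.

**Theorem 1.** *Let $n\ge2$, $0<|E|<\infty$ and $P(E)<\infty$. Then*
$$
D_r(E)\le D_r(B_{R_E})\qquad\text{for every } r>0 .
$$
*If equality holds for one $r>0$, then $E$ is a ball. Consequently, for every nonzero radial kernel $K$ as above,*
$$
\operatorname{Per}_K(E)\le \operatorname{Per}_K(B_{R_E}),
$$
*with equality only for balls.*

No monotonicity or regularity of $K$ is assumed, and $K\,dz$ may be replaced by a rotation-invariant measure on $\mathbb R^n\setminus\{0\}$. Letting $r\to\infty$ gives the classical isoperimetric inequality.

**Corollary 2 (Maz'ya's problem).** *Let $n\ge2$, $0<s<1$ and $q=\frac{n-s}{n-1}$. The best constant in (1) is*
$$
C_{n,s}=\frac{\omega_{n-1}\,(n\omega_n)^{1-q}}{2^s\,s}\;\mathrm B\Big(\frac{1-s}2,\frac{n+1}2\Big),
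$$
*where $\mathrm B$ is the beta function. Among sets of finite positive volume and finite perimeter, it is attained only by balls. Moreover, every $f\in BV(\mathbb R^n)$ satisfies*
$$
\iint\frac{|f(x)-f(y)|^q}{|x-y|^{n+s}}\,dx\,dy\le 2C_{n,s}\,|Df|(\mathbb R^n)^q,
$$
*with equality exactly for multiples of indicator functions of balls.*

The next application concerns the generalized liquid drop energy
$$
\mathcal E(E)=P(E)+\int_E\int_E K(x-y)\,dx\,dy .
$$
Put $c_n=\omega_{n-1}/(n\omega_n)$.

**Corollary 3.** *Let $n\ge3$, and let $K\ge0$ be radial, integrable and nonzero, with $\theta:=c_n\int|z|K(z)\,dz<\infty$. If $\theta\le1$, balls are the unique minimizers of $\mathcal E$ at every volume. If $\theta>1$, large balls are not minimizers.*

For $\theta<1$, Pegon [Pe] proved that minimizers of large volume exist and approach a ball. Goldman, Merlet and Pegon [GMP] proved that they are balls for large volume, under further assumptions on $K$. For the Yukawa kernel $e^{-\kappa|z|}/(2|z|)$ in $\mathbb R^3$, Corollary 3 says that balls minimize at every volume if and only if $\kappa^3\ge\pi$.

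The proof of Theorem 1 needs a curvature inequality. Call $E$ a *$\Lambda$-minimizer* if $0<|E|<\infty$, $P(E)<\infty$, and
$$
P(E)\le P(F)+\Lambda|E\triangle F|\qquad\text{whenever }|F|<\infty .
$$
Every bounded $C^2$ domain is a $\Lambda$-minimizer for some $\Lambda$. A $\Lambda$-minimizer has a bounded mean curvature $H$ (see Section 2), normalized so that $H=(n-1)/R$ on $\partial B_R$.

**Theorem 4.** *If $n\ge3$ and $E$ is a $\Lambda$-minimizer, then*
$$
\frac1{P(E)}\int_{\partial^*E}H^2\,d\mathcal H^{n-1}\ge\Big(\frac{n-1}{R_E}\Big)^2,
$$
*with equality only for balls.*

For $n=3$ this is Willmore's inequality. For smooth convex or outward minimizing sets it follows from Minkowski's inequality [AFM]. The weaker bound with $\|H\|_\infty^2$ on the left is due to Almgren [Al]. Brendle's inequalities [B1, B2] give the $L^2$ bound for smooth boundaries with a smaller constant.

To my knowledge, Theorem 1 is new in every dimension, and Corollary 2 is new for $n\ge4$. A stronger conjecture [DNRV, ACMM] compares $P_s$ with $P_t$ for $s<t<1$. It is not proved here.

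### Method

Suppose Theorem 1 fails, and choose a radius $r$ and a set $E$ that almost maximize the failure. Then $E$ is a $\Lambda$-minimizer. We decrease $r$ and at the same time move $\partial E$ by a multiple of its mean curvature. A triangle inequality, which is exact for balls, bounds the loss in $D_r$. Theorem 4 bounds from below the perimeter saved. Together they contradict maximality.

Testing a curvature inequality on an extremal set follows the strategy of Almgren [Al]. The proof of Theorem 4 uses the transport method of Brendle and Eichmair [BE], with a Gaussian measure as in [B2]. The sharp constant comes from keeping the resulting Gaussian integral exact (Lemma 7).

## 2. Preliminaries

Write $m=n-1$. For a set $E$ of finite perimeter, $\Sigma=\partial^*E$ is its reduced boundary and $\nu$ is its outer normal. Integrals over $\Sigma$ are taken with respect to $\mathcal H^m$.

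For sets of finite measure, $D_r(E)=\frac12\int|E\triangle(E+ru)|\,du$. Also $|E\triangle(E+ru)|\le r\int_\Sigma|u\cdot\nu|$ and $\int|u_1|\,du=2c_n$. Hence
$$
|D_r(E)-D_r(F)|\le|E\triangle F|,\qquad D_r(E)\le c_n\,r\,P(E). \tag{2}
$$

### Balls

For $p\ge0$ define $R$ by $p=n\omega_nR^m$, and set
$$
\beta(r,p):=D_r(B_R)=2\omega_m\int_0^{r/2}(R^2-y^2)_+^{m/2}\,dy . \tag{3}
$$
This function is continuous on $[0,\infty)^2$ and $C^1$ on $(0,\infty)^2$. Define
$$
\Theta(v)=\int_{S^{n-1}}|v+u_1|\,du=\int_{S^{n-1}}\max(|v|,|u_1|)\,du,\qquad v\in\mathbb R .
$$
The coordinate $u_1$ has density $mc_n(1-y^2)^{(n-3)/2}$ on $(-1,1)$. So $\Theta$ is even, $C^1$ and $1$-Lipschitz, and for $v\ge0$
$$
\Theta'(v)=2mc_n\int_0^{\min(v,1)}(1-y^2)^{\frac{n-3}2}\,dy,\qquad \Theta(v)-v\Theta'(v)=2c_n(1-v^2)_+^{m/2}. \tag{4}
$$
If $n\ge3$, then $\Theta'(v)/v$ is nonincreasing for $v>0$. Therefore
$$
\tau\mapsto\Theta(\sqrt\tau)\ \text{ is concave on }[0,\infty)\qquad(n\ge3). \tag{5}
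$$
Differentiating (3) and using (4), we get, with $\sigma=\min(1,r/2R)$,
$$
\beta_p=\frac Rm\,\Theta'(\sigma)>0,\qquad 2\beta_r=p\,\Theta(\sigma)-\beta_p\,\frac{p\,\sigma m}{R}. \tag{6}
$$

### Two elementary estimates

**Lemma 5.** *If $|E|,|F|<\infty$ and $0\le2h\le r$, then*
$$
D_r(E)\le D_{r-2h}(F)+\int_{S^{n-1}}|E\triangle(F+hu)|\,du .
$$

*Proof.* Apply the triangle inequality along the chain $E$, $F+hu$, $F+(r-h)u$, $E+ru$:
$$
|E\triangle(E+ru)|\le|E\triangle(F+hu)|+|F\triangle(F+(r-2h)u)|+|E\triangle(F-hu)| .
$$
Average over $u$ and divide by two. ∎

For $r<2R$, equality holds when $E=B_R$ and $F$ is the concentric ball of radius $\sqrt{R^2-h(r-h)}$. The four spheres in the chain then pass through a common $(n-2)$-sphere.

**Lemma 6.** *Let $|E|,P(E)<\infty$, and let $Y$ be a smooth vector field with $Y$ and $DY$ bounded. For small $h>0$,*
$$
|E\triangle(\mathrm{id}+hY)(E)|\le h\int_\Sigma|Y\cdot\nu|+Ch^2P(E),
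$$
*where $C$ and the range of $h$ depend only on $n$ and $\|Y\|_{C^1}$.*

*Proof.* Put $\Psi_\tau=\mathrm{id}+\tau Y$. For smooth $f\in W^{1,1}$, differentiate $f\circ\Psi_\tau^{-1}$ in $\tau$ and change variables. This gives
$$
\begin{aligned}
\|f\circ\Psi_h^{-1}-f\|_1&\le\int_0^h\!\!\int|\nabla f\cdot(D\Psi_\tau)^{-1}Y|\,\det D\Psi_\tau\,dx\,d\tau\\
&\le h\int|\nabla f\cdot Y|\,dx+Ch^2\|\nabla f\|_1 .
\end{aligned}
$$
Take for $f$ the mollification of $\chi_E$ at scale $\delta$. Then $\|\nabla f\|_1\le P(E)$ and $\int|\nabla f\cdot Y|\le\int_\Sigma|Y\cdot\nu|+C\delta P(E)$. Let $\delta\to0$. ∎

### Regularity of $\Lambda$-minimizers

Let $E$ be a $\Lambda$-minimizer, represented so that $\partial E$ is the support of its perimeter measure. We use three standard facts.

**(R1)** The set $\partial E$ is compact, by the density estimates and $|E|<\infty$. The set $\Sigma$ is relatively open and has full $\mathcal H^m$-measure in $\partial E$. Near each point of $\Sigma$, the set $E$ is the subgraph of a $C^{1,\alpha}$ function. If $n=2$, then $\Sigma=\partial E$. See [Mg, Theorems 21.11, 26.5, 28.1].

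**(R2)** If $E$ lies in a half-space whose boundary contains $x\in\partial E$, then $x\in\Sigma$. Indeed, a tangent cone at $x$ is a perimeter minimizing cone contained in a half-space, and so is a half-space. See [Mg, Theorem 28.6] and [Si, Theorem 36.5].

**(R3)** There is $H\in L^\infty(\Sigma)$ such that
$$
\frac d{dh}\Big|_{h=0}P\big((\mathrm{id}+hX)(E)\big)=\int_\Sigma\operatorname{div}_\Sigma X=\int_\Sigma H\,X\cdot\nu \tag{7}
$$
for all $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$. This follows by duality, since minimality and Lemma 6 give $|\int_\Sigma\operatorname{div}_\Sigma X|\le\Lambda\int_\Sigma|X\cdot\nu|$. The local graph functions thus solve the prescribed mean curvature equation with bounded right-hand side. By difference quotients and Calderón–Zygmund theory they belong to $W^{2,q}_{\rm loc}$ for every $q<\infty$ [GT, Chapters 8–9].

## 3. A Gaussian lemma

Let $m\ge2$, and let $\phi$ be the standard Gaussian density on $\mathbb R$. Put
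$$
I(\ell,k)=\int_{\mathbb R}(\ell+ky)_+^m\,\phi(y)\,dy,\qquad \ell\in\mathbb R,\ k\ge0 .
$$
This function is continuous and $m$-homogeneous. As a function of $\ell$ it increases from $0$ to $\infty$, strictly wherever it is positive. Hence the equation
$$
I(G(k),k)=I(0,1)
$$
defines a continuous function $G:[0,\infty)\to\mathbb R$, and $G(1)=0$.

**Lemma 7.** *There is $c=c(m)>0$ such that $G(k)>c\,(1-k^2)$ for all $k\ge0$ with $k\ne1$.*

*Proof.* Let $M_j(a)=\int_0^\infty z^j\phi(z-a)\,dz$, so that $M_m(a)=I(a,1)$. For $j\ge1$,
$$
M_j'=jM_{j-1}=M_{j+1}-aM_j .
$$
The ratio $\varrho=M_m/M_{m-1}$ therefore satisfies
$$
\varrho'=m+a\varrho-\varrho^2=\frac{M_{m+1}M_{m-1}-M_m^2}{M_{m-1}^2}>0,
$$
where positivity follows from Cauchy–Schwarz. Put $\varrho_0=\varrho(0)$. Taking $a=0$ shows that $\varrho_0^2<m$.

We claim that
$$
\varrho(a)^2<a^2+\varrho_0^2\quad(a<0),\qquad \varrho(a)^2>a^2+\varrho_0^2\quad(a>0). \tag{8}
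$$
The first inequality holds because $\varrho$ is positive and increasing. For the second, let $Q=\varrho^2-a^2$. At any $a\ge0$ with $Q(a)=\varrho_0^2$ we have $\varrho>a$, and so
$$
\varrho'=m-\frac{\varrho_0^2\,\varrho}{\varrho+a}>\frac{ma}{\varrho+a}\ge\frac{ma}{2\varrho}\ge\frac a\varrho .
$$
Thus $Q'>0$ at every such point. Since $Q(0)=\varrho_0^2$, it follows that $Q>\varrho_0^2$ on $(0,\infty)$. This proves (8).

Now set
$$
N(a)=\Big(\frac{M_m(a)}{M_m(0)}\Big)^{1/m},\qquad d(a)=\operatorname{arsinh}(a/\varrho_0)-\log N(a).
$$
Then $d(0)=0$ and $d'(a)=(a^2+\varrho_0^2)^{-1/2}-1/\varrho(a)$. By (8), $d'$ has the sign of $a$. So $d(a)>0$ for $a\neq0$. With $c=\varrho_0/2$, this reads
$$
a>c\,\big(N(a)-N(a)^{-1}\big)\qquad(a\ne0).
$$
For $k>0$ with $k\ne1$, take $a=G(k)/k$. By homogeneity $N(a)=1/k$. Hence $a\neq0$ and $G(k)>c(1-k^2)$.

Finally, $G(0)=M_m(0)^{1/m}$, and $M_m(a)\sim a^m$ as $a\to\infty$. Since $d$ is positive and increasing on $(0,\infty)$, we get $0<\lim_{a\to\infty}d(a)=\log(G(0)/c)$. This is the case $k=0$. ∎

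## 4. The curvature inequality

We first record the rigidity statement that we need. The argument is Almgren's [Al].

**Lemma 8.** *Let $n\ge2$. If a $\Lambda$-minimizer $E$ has $|H|=m/R_E$ almost everywhere, then $E$ is a ball.*

*Proof.* Scale so that $R_E=1$. Let $\Gamma$ be the compact set of points of $\partial E$ that lie on the boundary of the convex hull of $\partial E$. By (R2), $\Gamma\subset\Sigma$ and $\nu(\Gamma)=S^{n-1}$.

By (R3), $\nu$ is locally $W^{1,q}$ with $q>m$, so the area formula applies to it. At almost every point of $\Gamma$, the shape operator $A=\nabla_\Sigma\nu$ is positive semidefinite with trace $H$. Hence
$$
n\omega_n\le\int_\Gamma\det A\le\int_\Gamma(H/m)^m=\mathcal H^m(\Gamma)\le P(E)=n\omega_n .
$$
Equality holds throughout. So $\Gamma=\partial E=\Sigma$, and $A$ is the identity almost everywhere. Thus $x-\nu(x)$ is locally constant on the compact $C^1$ hypersurface $\Sigma$. Every component is therefore a unit sphere. Since $P(E)=n\omega_n$, there is exactly one. ∎

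**Proof of Theorem 4.** Scale so that $R_E=1$. We will prove
$$
\int_\Sigma G(|H|/m)\le0. \tag{9}
$$
By Lemma 7, this gives $\int_\Sigma H^2\ge m^2P(E)$, with equality only if $|H|=m$ almost everywhere. Lemma 8 then completes the proof.

*Step 1: the transport.* Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. Fix $L>0$ and put $\lambda=\gamma(B_L)^{1/m}$. By the Brenier–McCann theorem [Mc], there is a convex function $\varphi$ on $B_L$ whose gradient pushes $\lambda^{-m}\gamma|_{B_L}$ forward to $(n\omega_n)^{-1}\mathcal H^m|_\Sigma$. The function
$$
\psi(x)=\sup_{\xi\in B_L}\big(x\cdot\xi-\varphi(\xi)\big)
$$
is finite, convex and $L$-Lipschitz on $\mathbb R^n$. If $x=\nabla\varphi(\xi)$, then $\xi\in\partial\psi(x)$. So every Borel set $S\subset\Sigma$ satisfies
$$
\frac{\lambda^m}{n\omega_n}\,\mathcal H^m(S)\le\gamma(\partial\psi(S)). \tag{10}
$$

Let $\psi_\delta$ be mollifications of $\psi$, and put
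$$
\ell_\delta=\operatorname{div}_\Sigma\nabla\psi_\delta-H\,\nabla\psi_\delta\cdot\nu .
$$
This is the Laplacian of $\psi_\delta$ on $\Sigma$. By convexity, (7) and the boundedness of $\Sigma$,
$$
\ell_\delta\ge-L|H|,\qquad\int_\Sigma\ell_\delta=0. \tag{11}
$$

*Step 2: local coordinates.* Near a point of $\Sigma$, after a rotation, $E$ is the subgraph of a function $f$ on an open set $\Omega\subset\mathbb R^m$. Put
$$
J(x)=(x,f(x)),\qquad W=\sqrt{1+|Df|^2},\qquad g=\mathrm{Id}+Df\otimes Df .
$$
Let $(g^{ij})=g^{-1}$, and sum over repeated indices. Then $\det g=W^2$, $\nu=(-Df,1)/W$, and $g^{ij}f_{ij}=-WH$ almost everywhere.

Let $w=\psi\circ J$ and $w_\delta=\psi_\delta\circ J$. The chain rule gives
$$
D^2w_\delta=DJ^T(D^2\psi_\delta)\,DJ+(\partial_n\psi_\delta)D^2f\ge-L|D^2f|\,\mathrm{Id},
$$
$$
\ell_\delta=g^{ij}(w_\delta)_{ij}+\frac HW\,Df\cdot Dw_\delta .
$$
We have $w_\delta\to w$ uniformly, and $Dw_\delta\to Dw$ weakly-$*$ in $L^\infty_{\rm loc}$. By the lower bound on $D^2w_\delta$, the distribution $D^2w$ is a measure with positive semidefinite singular part, and $D^2w_\delta\to D^2w$ weakly as measures.

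Let $(w_{ij})$ be the density of the absolutely continuous part of $D^2w$, and put
$$
\ell=g^{ij}w_{ij}+\frac HW\,Df\cdot Dw .
$$
Since $(g^{ij})$ is continuous and positive definite,
$$
\lim_{\delta\to0}\int_\Sigma\zeta\,\ell_\delta\ge\int_\Sigma\zeta\,\ell \tag{12}
$$
for every continuous $\zeta\ge0$ with compact support in this chart.

*Step 3: a pointwise bound for $\ell$.* Both $Dw$ and $Df$ are locally $BV$. Hence there is a Borel set $\Omega_0\subset\Omega$ of full measure at each point of which the following hold:

- $Dw$ and $Df$ are approximately differentiable, with differentials $(w_{ij})$ and $(f_{ij})$;
- $w$ and $f$ have the corresponding second-order Taylor expansions in the $L^1$-mean sense.

See [EG, §6.1] and the $L^1$ expansion in the proof of Aleksandrov's theorem in [EG, §6.4], which uses only that the gradient is $BV$.

Let $x\in\Omega_0$ and $\xi=(\xi',t)\in\partial\psi(J(x))$. The function $z\mapsto w(z)-\xi'\cdot z-tf(z)$ has a minimum at $x$. Its Taylor expansion gives
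$$
\xi=\Phi(x,t):=\big(Dw(x)-tDf(x),\,t\big),\qquad A(x,t):=(w_{ij}-tf_{ij})\ge0 .
$$
The set $\Omega_0\times\mathbb R$ is a countable union of measurable sets on which $\Phi$ is Lipschitz. So the area formula applies to $\Phi$, with Jacobian $|\det A|$ [Fe, 3.1.8, 3.2.5].

Put $y=\Phi\cdot\nu=tW-Df\cdot Dw/W$. Then
$$
|\Phi|^2\ge y^2,\qquad dy=W\,dt,\qquad g^{ij}A_{ij}=\ell+Hy .
$$
Where $A\ge0$, the arithmetic–geometric mean inequality gives
$$
\det A\le W^2\Big(\frac{\ell+Hy}m\Big)_+^m .
$$
Therefore, for every Borel set $V\subset\Omega_0$,
$$
\begin{aligned}
\gamma\big(\partial\psi(J(V))\big)&\le(2\pi)^{-n/2}\int_V\int_{\{t:\,A(x,t)\ge0\}}e^{-|\Phi|^2/2}\det A\,dt\,dx\\
&\le(2\pi)^{-m/2}\int_V I\Big(\frac\ell m,\frac{|H|}m\Big)\,W\,dx .
\end{aligned}
$$
Computing $\gamma(\mathbb R^n)=1$ in polar coordinates gives $n\omega_n(2\pi)^{-m/2}I(0,1)=1$. Since $W\,dx$ is the area element and $V$ is arbitrary, (10) yields
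$$
I\Big(\frac\ell m,\frac{|H|}m\Big)\ge\lambda^mI(0,1)\qquad\text{a.e.}
$$
By homogeneity and the definition of $G$, this means
$$
\ell\ge m\lambda\,G\Big(\frac{|H|}{m\lambda}\Big)\qquad\text{a.e.} \tag{13}
$$

*Step 4: integration.* Let $\zeta\in C_c(\Sigma)$ with $0\le\zeta\le1$. Use (12) and (13) with a partition of unity, and then use (11):
$$
m\lambda\int_\Sigma\zeta\,G\Big(\frac{|H|}{m\lambda}\Big)\le\lim_{\delta\to0}\int_\Sigma\zeta\,\ell_\delta=-\lim_{\delta\to0}\int_\Sigma(1-\zeta)\,\ell_\delta\le L\int_\Sigma(1-\zeta)|H| .
$$
Let $\zeta\uparrow1$, so that the right side tends to zero. Then let $L\to\infty$, so that $\lambda\to1$. Since $H$ is bounded and $G$ is continuous, we obtain (9). ∎

## 5. Proof of Theorem 1

Let $\mathcal M$ be the complete metric space of sets of finite measure, with distance $|E\triangle F|$. For $\varepsilon\ge0$ define
$$
\mathcal F_\varepsilon(r,E)=D_r(E)-\beta(r,P(E))-\varepsilon\big(r+P(E)\big),
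$$
with value $-\infty$ if $P(E)=\infty$.

**Lemma 9.** *Let $\varepsilon,\eta\ge0$ and $r>0$, and let $E\in\mathcal M$ have $0<p:=P(E)<\infty$. Suppose that*
$$
\mathcal F_\varepsilon(r',F)\le\mathcal F_\varepsilon(r,E)+\eta\big(r-r'+|E\triangle F|\big)\qquad\text{for all }r'\in[0,r],\ F\in\mathcal M. \tag{14}
$$
*Then $E$ is a $\Lambda$-minimizer for some $\Lambda$, and every $v\in L^1(\Sigma)$ satisfies*
$$
2(\beta_r+\varepsilon)\le\int_\Sigma\Big(\Theta(v)-(\beta_p+\varepsilon)Hv+\eta|v|\Big)+2\eta . \tag{15}
$$
*The derivatives of $\beta$ are evaluated at $(r,p)$.*

*Proof.* The function $\beta(r,\cdot)$ is continuous and strictly increasing, with positive derivative at $p$. So there is $c>0$ such that $\beta(r,p)-\beta(r,p')\ge c(p-p')$ for $0\le p'\le p$. If $P(F)<p$, then (14) with $r'=r$ and (2) give
$$
c\,\big(p-P(F)\big)\le(1+\eta)\,|E\triangle F| .
$$
Thus $E$ is a $\Lambda$-minimizer.

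Let $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$, $E_h=(\mathrm{id}+hX)(E)$ and $v=-X\cdot\nu$. Apply Lemma 5 with $F=E_h$, and then Lemma 6 with $Y=X+u$. Since $\int|(X+u)\cdot\nu|\,du=\Theta(v)$, we get
$$
D_r(E)-D_{r-2h}(E_h)\le h\int_\Sigma\Theta(v)+O(h^2).
$$
By (7) and Lemma 6 we also have
$$
P(E_h)=p-h\int_\Sigma Hv+o(h),\qquad|E\triangle E_h|\le h\int_\Sigma|v|+O(h^2).
$$
Insert $(r',F)=(r-2h,E_h)$ in (14), divide by $h$, and let $h\downarrow0$. This gives (15) for $v=-X\cdot\nu$. Such functions are dense in $L^1(\Sigma)$, and the right side of (15) is continuous on $L^1(\Sigma)$. ∎

### The choice of velocity

In the setting of Lemma 9, put $R=R_E$ and $\sigma=\min(1,r/2R)$. There is a function $v_0$ on $\Sigma$ with
$$
\int_\Sigma\Theta(v_0)\le p\,\Theta(\sigma),\qquad\int_\Sigma Hv_0\ge\frac{p\,\sigma m}R,\qquad\int_\Sigma|v_0|\le p. \tag{16}
$$

If $n\ge3$, let $\bar H=(p^{-1}\int_\Sigma H^2)^{1/2}$. Theorem 4 gives $\bar H\ge m/R$. Take $v_0=\sigma H/\bar H$. The first inequality in (16) follows from (5) and Jensen's inequality. The second holds because $\int_\Sigma Hv_0=p\sigma\bar H$. The third follows from Cauchy–Schwarz.

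If $n=2$, take $v_0=\sigma$ where $H\ge0$ and $v_0=-\sigma$ elsewhere. By (R1) and (R3), $\Sigma$ is a nonempty finite union of simple closed $C^{1,1}$ curves. Hence $\int_\Sigma|H|\ge2\pi=p/R$, and (16) follows.

In both cases, (6) and (16) give
$$
\int_\Sigma\big(\Theta(v_0)-\beta_pHv_0\big)\le2\beta_r. \tag{17}
$$

### The inequality

Suppose that $D_T(E_0)>\beta(T,P(E_0))$ for some $T>0$ and some $E_0\in\mathcal M$ of finite perimeter. Fix $\varepsilon>0$ with $\mathcal F_\varepsilon(T,E_0)>0$.

The function $\mathcal F_\varepsilon$ is upper semicontinuous on $[0,T]\times\mathcal M$. Indeed, $D_r(E)$ is jointly continuous, $P$ is lower semicontinuous, and $\beta(r,p)+\varepsilon p$ is continuous and increases to infinity with $p$.

For $r\le T$, (2) and (3) give
$$
\mathcal F_\varepsilon(r,E)\le P(E)\left[c_nT\left(1-\Big(1-\frac{T^2}{4R_E^2}\Big)_+^{m/2}\right)-\varepsilon\right].
$$
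So there is $p_*=p_*(n,T,\varepsilon)$ such that $\mathcal F_\varepsilon<0$ whenever $P(E)>p_*$. In particular, $\mathcal F_\varepsilon$ is bounded above by $c_nTp_*$.

Choose $0<\eta<2\varepsilon/(2+p_*)$. Ekeland's variational principle [Ek] gives $(r,E)\in[0,T]\times\mathcal M$ which satisfies (14) and
$$
\mathcal F_\varepsilon(r,E)\ge\mathcal F_\varepsilon(T,E_0)>0 .
$$
Positivity forces $r>0$ and $0<P(E)\le p_*$. We may therefore use (15) with $v=v_0$. By (16) and (17),
$$
2\beta_r+2\varepsilon\le2\beta_r+\eta\,(2+p_*).
$$
This contradicts the choice of $\eta$. Hence $D_r(E)\le\beta(r,P(E))$ for all $r$ and all $E\in\mathcal M$ of finite perimeter.

### The equality case

Suppose that $|E|>0$ and $D_r(E)=\beta(r,P(E))$ for some $r>0$. We have just shown that $\mathcal F_0\le0$, so (14) holds with $\varepsilon=\eta=0$. By (15), equality holds in (17), and $v_0$ minimizes $\int_\Sigma(\Theta(v)-\beta_pHv)$ over $L^1(\Sigma)$.

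If $n\ge3$, equality in (17) forces $\bar H=m/R$, because $\beta_p\sigma>0$. By Theorem 4, $E$ is a ball.

If $n=2$, minimality of $v_0$ gives $\beta_pH=\Theta'(v_0)$ almost everywhere. Since $|v_0|=\sigma$, (6) gives $|H|=1/R$. By Lemma 8, $E$ is a ball.

Finally, for radial $K$ we have $\operatorname{Per}_K(E)=\int D_{|z|}(E)K(z)\,dz$, and this is finite for balls. The statements about $\operatorname{Per}_K$ follow by integration. The same argument applies to a rotation-invariant measure. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** By Theorem 1 and scaling,
$$
P_s(E)\le P_s(B_1)\,R_E^{n-s}=P_s(B_1)\Big(\frac{P(E)}{n\omega_n}\Big)^q,
$$
with equality only for balls. Integration by parts and (3) give
$$
P_s(B_1)=\frac{n\omega_n\omega_m}s\int_0^2r^{-s}\Big(1-\frac{r^2}4\Big)^{m/2}dr=\frac{n\omega_n\omega_m}{2^s\,s}\,\mathrm B\Big(\frac{1-s}2,\frac{n+1}2\Big).
$$
This is the stated constant.

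The passage to functions is Maz'ya's coarea argument, as used also in [FLZ]. Put $E_t=\{f>t\}$ for $t>0$ and $E_t=\{f<t\}$ for $t<0$. These sets have finite measure, and
$$
|f(x)-f(y)|=\int_{\mathbb R}|\chi_{E_t}(x)-\chi_{E_t}(y)|\,dt .
$$
Minkowski's integral inequality and the coarea formula give
$$
\Big(\iint\frac{|f(x)-f(y)|^q}{|x-y|^{n+s}}\,dx\,dy\Big)^{1/q}\le\int_{\mathbb R}\big(2P_s(E_t)\big)^{1/q}dt\le(2C_{n,s})^{1/q}\,|Df|(\mathbb R^n).
$$

Suppose equality holds. Then almost every $E_t$ is a ball or a null set. Since $q>1$, equality in Minkowski's inequality makes the functions $|\chi_{E_t}(x)-\chi_{E_t}(y)|$ multiples of a single function, for almost every $t$. So these balls coincide, and $f$ is a multiple of the indicator function of a ball. The converse is immediate. ∎

**Proof of Corollary 3.** We have
$$
\mathcal E(E)=\|K\|_{L^1}|E|+P(E)-\operatorname{Per}_K(E).
$$
Put $e(R)=P(B_R)-\operatorname{Per}_K(B_R)$. For $n\ge3$, (4) gives $\Theta'(\sigma)\le2mc_n\sigma$. By (6), this implies $\beta_p\le c_nr$. Hence
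$$
e'(R)\ge(1-\theta)\,\frac d{dR}P(B_R).
$$

Suppose $\theta\le1$, so that $e$ is nondecreasing. Let $|E|=|B_R|$ and $P(E)<\infty$. The isoperimetric inequality gives $R_E\ge R$, and Theorem 1 gives
$$
P(E)-\operatorname{Per}_K(E)\ge e(R_E)\ge e(R).
$$
The first inequality is strict unless $E$ is a ball. So balls are the unique minimizers.

Suppose $\theta>1$. By (3) and monotone convergence, $e(R)/P(B_R)\to1-\theta<0$ as $R\to\infty$. Hence, for large $R$,
$$
2e(2^{-1/n}R)=\big(2^{1/n}+o(1)\big)\,e(R)<e(R).
$$
Since $K\in L^1$, the interaction between two balls tends to zero as they move apart. So two distant balls, each of half the volume, have less energy than $B_R$. ∎
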